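\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\D}{{\mathcal D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[A Beurling theorem for all subdiagonal algebras]{A Beurling theorem
for all subdiagonal algebras, and Arveson's maximality problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the Beurling theorem of Blecher and Labuschagne for every
weak* closed subdiagonal subalgebra of an arbitrary von Neumann algebra
$M$, and every invariant subspace of the Haagerup space $L^p(M)$,
$0 < p \leq \infty$. The lattice of invariant subspaces turns out not
to depend on $p$. No maximality hypothesis is needed, because we show
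that weak* closed subdiagonal algebras are always maximal. This answers
a question raised by Arveson in 1967. We also sharpen the converse of
the Beurling theorem, by showing that the unique normal state extension
property alone implies maximal subdiagonality. This answers a question
of Blecher and Labuschagne.
\end{abstract}

\maketitle

\section{Introduction}

Beurling's theorem describes the simply invariant subspaces of $L^2$ of
the circle as the unimodular multiples of $H^2$. Blecher and Labuschagne
\cite[Theorem 1.1]{BL} found the form which this takes for a maximal
subdiagonal algebra whose expectation preserves a faithful normal
tracial state. For $1 \leq p \leq \infty$, each invariant subspace of
$L^p$ is a column sum of spaces $u_i H^p$ and of a remainder which has
no wandering vectors. They also showed that this structure characterizes
such algebras. Our purpose is to remove the trace, the maximality, and
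the restriction on $p$ from their theorem, and to weaken the hypothesis
of its converse.

In what follows $M$ is any von Neumann algebra, and $\Phi$ is a faithful
normal conditional expectation of $M$ onto a von Neumann subalgebra
$\D$. By a {\em $\Phi$-subalgebra} we mean a weak* closed subalgebra $A$
of $M$, containing $\D$, on which $\Phi$ is multiplicative. Then
$A_0 = A \cap \Ker \Phi$ is an ideal of $A$, and $A \cap A^* = \D$ since
$\Phi$ is faithful. (A star on a set denotes the set of adjoints.) If
$\Phi$ preserves a faithful normal tracial state, these are the tracial
subalgebras of \cite{BL}. Following Arveson \cite{AIOA}, $A$ is
{\em subdiagonal} if $A + A^*$ is weak* dense in $M$, and {\em maximal
subdiagonal} if in addition no larger algebra is subdiagonal with
respect to $\Phi$.

We work in Haagerup's spaces $L^p(M)$, with the functional $\tr$ on
$L^1(M)$. The closed linear span of $Y \subset L^p(M)$ is written
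$[Y]_p$. When $p = \infty$, closures always refer to the weak* topology.
Put $H^p = [L^p(\D) A]_p$ and $H^p_0 = [L^p(\D) A_0]_p$. As in
\cite{BL2}, $A$ has the {\em unique normal state extension property} if
\begin{equation} \tag{U}
g \in L^1(M)_+ , \quad \tr(g A_0) = 0 \qquad \Longrightarrow \qquad
g \in L^1(\D).
\end{equation}
A subdiagonal algebra satisfies (U), since $A_0 + A_0^*$ is then weak*
dense in $\Ker \Phi$.

The theorem of \cite{BL}, which builds on work of Saito \cite{Sai} and
of Nakazi and Watatani \cite{N}, has been extended several times. Chen,
Hadwin and Shen \cite{CHS} treated unitarily invariant norms, and Sager
\cite{Sag} treated $0 < p \leq \infty$ when $\Phi$ preserves a
semifinite trace. Less is known without a trace. For maximal subdiagonal
subalgebras of a $\sigma$-finite $M$, the case $p = 2$ is due to
Labuschagne \cite{L}. Bekjan and Raikhan \cite{BR} reached
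$1 \leq p < \infty$, under the additional assumption that the invariant
subspace can be recovered from an associated subspace of $L^2(M)$. Zhang
and Ji \cite{ZJ} obtained a Beurling theorem, and an isomorphism of the
invariant subspace lattices for $1 \leq p \leq \infty$, for the special
class of `type 1' subdiagonal algebras. Parts of the theory are carried
beyond the $\sigma$-finite case in \cite{BLc,LX}, for algebras invariant
under a modular group.

Two questions stand in the way of a general statement. The first is
Arveson's question \cite{AIOA} whether a weak* closed subdiagonal
algebra must be maximal. Exel \cite{E} proved this when $\Phi$ preserves
a faithful normal tracial state. Ji, Ohwada and Saito \cite{JOS} settled
the case $M = B(H)$, and showed that maximality implies invariance under
the modular group of a $\Phi$-invariant faithful normal state. Xu
\cite{Xu} proved that conversely such invariance implies maximality (see
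also \cite[Section 6]{LX}). The second question concerns tracial
subalgebras. By \cite{BL2}, such an algebra is maximal subdiagonal if it
satisfies (U) and $A + A^*$ is dense in $L^2(M)$. Blecher and
Labuschagne asked whether (U) suffices (see \cite{BLu} and
\cite[Section 3]{BLs}). For function algebras, uniqueness criteria of
this kind go back to Lumer, and to Hoffman and Rossi \cite{Lu,HR}. To
our knowledge both questions have remained open. We answer them
together.

\begin{theorem} \label{max}
For a $\Phi$-subalgebra $A$ of $M$ the following are equivalent:
\begin{itemize}
\item[(i)] $A$ has the unique normal state extension property,
\item[(ii)] $A$ is subdiagonal,
\item[(iii)] $A$ is maximal subdiagonal.
\end{itemize}
If these hold, then
$A = \{ x \in M : \Phi(A_0 x) = 0 \} = \{ x \in M : \Phi(x A_0) = 0 \}$.
\end{theorem}

An {\em invariant subspace} will mean a closed subspace $K$ of $L^p(M)$
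with $KA \subset K$. Haagerup's spaces are not nested, so one cannot
change the exponent by taking closures and intersections. Instead, for
$Y \subset M$ and a closed subspace $K$ of $L^p(M)$, we set
$$Y_{(p)} = [Y L^p(\D)]_p , \qquad
K^\flat = \{ x \in M : x L^p(\D) \subset K \}.$$
The {\em wandering subspace} of an invariant subspace $K$ of $L^p(M)$ is
defined to be
$$W = V_{(p)}, \qquad \text{where } \;
V = \{ w \in K^\flat : w^* K^\flat \subset A \}.$$
We call $K$ {\em type 1} if $K = [WA]_p$, and {\em type 2} if
$K = [K A_0]_p$. Part (3) below shows that for subdiagonal $A$ and
$p = 2$ the space $W$ is the familiar $K \ominus [KA_0]_2$. In the
tracial case $K^\flat = K \cap M$, and the terminology reduces to that
of \cite{BL}. Finally, $K = \oplus^{col}_i \, K_i$ means that $K$ is the
closed span of subspaces $K_i$ with $K_i^* K_j = (0)$ for $i \neq j$.
This is the column sum of Junge and Sherman \cite{JS}. We can now state
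the main result.

\begin{theorem} \label{main}
Let $A$ be a subdiagonal subalgebra of a von Neumann algebra $M$, let
$0 < p \leq \infty$, and let $K$ be an invariant subspace of $L^p(M)$,
with wandering subspace $W$.
\begin{itemize}
\item[(1)] There is exactly one decomposition
$K = K_1 \oplus^{col} K_2$ into invariant subspaces with $K_1$ of type 1
and $K_2$ of type 2.
\item[(2)] $K$ is of type 1 precisely when
$K = \oplus^{col}_i \, u_i H^p$ for a family of partial isometries
$u_i \in M$ with $u_i^* u_i \in \D$, and $u_i^* u_j = 0$ for $i \neq j$.
\item[(3)] $W$ is a closed right $\D$-module with
$W^* W \subset L^{p/2}(\D)$. Moreover $K = W \oplus [KA_0]_p$, and the
associated projection onto $W$ is contractive. Thus $K/[KA_0]_p$ is
isometrically $\D$-isomorphic to $W$.
\item[(4)] The map $K \mapsto K^\flat$ is a lattice isomorphism from the
invariant subspaces of $L^p(M)$ onto those of $M$, with inverse
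$X \mapsto X_{(p)}$.
\end{itemize}
Conversely, let $A$ be any $\Phi$-subalgebra, and take the wandering
subspace of an invariant subspace $K$ of $L^2(M)$ to be
$W = K \ominus [KA_0]_2$. If {\rm (2)} holds for all such $K$, or if
$W^* W \subset L^1(\D)$ for all such $K$, then $A$ is maximal
subdiagonal.
\end{theorem}

The converse improves on \cite{BL} even for tracial subalgebras, since
there (1) is assumed as well. Note that (1) by itself is not enough: if
$A = \D \neq M$, then every invariant subspace of $L^2(M)$ equals its
wandering subspace.

Theorem \ref{max} is proved in Section 2. It comes from a single
identity for the projection of a bounded vector onto an invariant
subspace (Lemma \ref{key}). Part (4) of Theorem \ref{main} is proved in
Section 3, and the rest in Section 4. We use neither the tracial theory
nor Haagerup's reduction theorem.

We end the introduction by listing the standard facts about $L^p(M)$
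which we need. General references are \cite{Terp,FK,JS,JX}.

\smallskip

(F1) H\"older's inequality holds, with constant 1, for all exponents in
$(0,\infty]$. By polar decomposition, $L^p = L^q \cdot L^r$ if
$1/p = 1/q + 1/r$. For $1 \leq p < \infty$ with conjugate index $p'$,
the pairing $\tr(\xi \eta) = \tr(\eta \xi)$ identifies the dual of
$L^p(M)$ with $L^{p'}(M)$.

(F2) Let $\xi \in L^p(M)$, $p < \infty$. If a bounded net $x_\alpha$
converges strongly to $x$, then $x_\alpha \xi \to x \xi$ in $L^p(M)$
(see \cite[Lemma 2.3]{J}; for $p < 1$ factor $\xi$ through $L^2$).
Hence, by the Krein--Smulian theorem, $\{ x \in M : x \xi \in K \}$ is
weak* closed for each closed subspace $K$ of $L^p(M)$.

(F3) Let $p < \infty$. If $g \in L^p(M)_+$ has support $e$, then
$[gM]_p = e L^p(M)$, and $\xi g = 0$ implies $\xi e = 0$ for $\xi$ in
any $L^q(M)$. If $0 \leq g \leq g'$, then $g^t \leq (g')^t$ for
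$0 < t \leq 1$. If $\xi, \eta \in L^2(M)$ and
$\xi^* \xi \leq C \eta^* \eta$, then $\xi \in M \eta$.

(F4) By means of $\Phi$, each $L^p(\D)$ is a closed subspace of
$L^p(M)$, compatibly with products, adjoints, powers and polar
decompositions. Here $L^1(\D)$ is the annihilator of $\Ker \Phi$, so an
element of $L^1(\D)$ which annihilates $\D$ is zero. For $p \geq 1$
there is a contractive projection of $L^p(M)$ onto $L^p(\D)$ which takes
$\delta x \delta'$ to $\delta \Phi(x) \delta'$, for $x \in M$,
$\delta \in L^q(\D)$, $\delta' \in L^r(\D)$ and $1/p = 1/q + 1/r$ (see
\cite[Section 2]{JX} and \cite[Section 3]{LX}).

(F5) Let $\Sigma$ be the set of nonzero $\sigma$-finite projections of
$\D$. It is closed under countable suprema, and increases to $1$. For
$e \in \Sigma$ we identify $L^p(eMe)$ with $e L^p(M) e$, and we fix
$h_e \in L^1(\D)_+$ with support $e$ and $\tr(h_e) = 1$. This is the
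density of a $\Phi$-invariant faithful normal state of $eMe$. If
$p < \infty$, each $\xi \in L^p(M)$ lies in some $L^p(eMe)$. Indeed it
is enough that $e$ dominate the support of the restriction to $\D$ of
the functional with density $|\xi|^p + |\xi^*|^p$.

\section{Invariant subspaces of $L^2(M)$, and maximality}

In this section $A$ is a $\Phi$-subalgebra satisfying (U). Note that
$A^*$ is then another. Until the proof of Theorem \ref{max} we also
assume that $M$ has a faithful normal state
$\varphi = \varphi \circ \Phi$. Let $h \in L^1(\D)$ be its density, and
put $\Omega = h^{1/2}$. Then $M \Omega$ is dense in $L^2(M)$, and
$$H^2_0 = [\Omega A_0]_2, \qquad H^2 = L^2(\D) \oplus H^2_0 ,$$
the sum being orthogonal for
$\langle \xi, \eta \rangle = \tr(\eta^* \xi)$. Let $E$ and $P$ be the
orthogonal projections onto $L^2(\D)$ and $H^2_0$. Elements of $M$ act
on $L^2(M)$ by left multiplication. For $f, g \in L^1(M)$ we write
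$f \equiv g$ if $f - g \in L^1(\D)$.

\begin{lemma} \label{key}
Let $K$ be an invariant subspace of $L^2(M)$, let $y \in M$, and let
$b \in M$ be positive and invertible. Suppose that $k \in K$ and
$bk - y \Omega \perp K$. Then
$$k^* b k \equiv \Omega \rho + \rho^* \Omega, \qquad \text{where } \;
\rho = (1 - P)(y^* k).$$
\end{lemma}

\begin{proof}
Let $Q$ be the projection onto $K$. The operator $Qb|_K$ is invertible
on $K$, so $C = (Qb|_K)^{-1} Q y$ is a bounded operator from $L^2(M)$
into $K$, and $k = C \Omega$. For small $t > 0$ define
$$\eta_t = (1 - t P y^* C)^{-1} \Omega, \qquad k_t = C \eta_t .$$
Then $\eta_t = \Omega + t P(y^* k_t)$, and therefore
$$\eta_t A_0 \subset H^2_0, \qquad \eta_t - t y^* k_t \perp H^2_0,
\qquad k_t A_0 \subset K, \qquad b k_t - y \eta_t \perp K .$$
These four relations show that $\tr(g_t A_0) = 0$, where
$$g_t = (\eta_t - t y^* k_t)^* \eta_t + t \, (b k_t - y \eta_t)^* k_t .$$
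Completing the square gives
$$g_t = \eta_t^* (1 - t y^* b^{-1} y) \eta_t
+ t \, | b^{1/2} k_t - b^{-1/2} y \eta_t |^2 ,$$
which is positive for small $t$. By (U), $g_t \in L^1(\D)$.

Put $\eta = P(y^* k)$. In $L^2$-norm we have
$\eta_t = \Omega + t \eta + O(t^2)$ and $k_t = k + O(t)$. So as
$t \to 0$, the element $(g_t - h)/t$ of $L^1(\D)$ converges in
$L^1$-norm to
$$\Omega \eta + \eta^* \Omega - k^* y \Omega + k^* b k - \Omega y^* k
= k^* b k - \Omega \rho - \rho^* \Omega .$$
Since $L^1(\D)$ is closed, we are done.
\end{proof}

{\bf Remark.} If $A$ is known to be subdiagonal, as in Arveson's
problem, the lemma can be checked directly. For $a \in A_0$ we have
$\tr(k^* b k a) = \tr(\Omega y^* k a) = \tr(\Omega \rho a)$ and
$\tr(\rho^* \Omega a) = 0$. So the selfadjoint element
$k^* b k - \Omega \rho - \rho^* \Omega$ annihilates $A_0 + A_0^*$, and
hence $\Ker \Phi$.

\medskip

We apply the lemma three times. Let $J \xi = \xi^*$, and let $\Delta$
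and $\sigma_t$ be the modular operator and modular group of $\varphi$.
Thus $M \Omega$ is a core for $\Delta^{1/2}$, with
$\Delta^{1/2}(x \Omega) = \Omega x$, and
$\Delta^{it}(x \Omega) = \sigma_t(x) \Omega$. For
$\xi, \zeta \in L^2(M)$,
\begin{equation} \label{dom}
\Omega \xi = \zeta \Omega \quad \Longrightarrow \quad
\xi \in {\rm Dom}(\Delta^{1/2}) \; \text{ and } \;
\Delta^{1/2} \xi = \zeta .
\end{equation}
Indeed the hypothesis gives
$\langle \xi, \Delta^{1/2} (x \Omega) \rangle = \tr(x^* \Omega \xi)
= \langle \zeta, x \Omega \rangle$ for all $x \in M$, and $\Delta^{1/2}$
is selfadjoint. For subdiagonal algebras the next result goes back to
\cite{JOS}. The point here is that it follows from (U).

\begin{proposition} \label{l2}
We have $L^2(M) = H^2_0 \oplus L^2(\D) \oplus (H^2_0)^*$ orthogonally,
and the projection onto $H^2$ commutes with the spectral projections of
$\Delta$.
\end{proposition}

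\begin{proof}
Take $K = L^2(M)$, $y = b$ and $k = \Omega$ in Lemma \ref{key}. After
rearranging, we obtain
$$\Omega x \Omega \equiv \Omega \, P(x \Omega)
+ (P(x^* \Omega))^* \, \Omega$$
for $x = b$. Both sides are linear in $x$, so this holds for all
$x \in M$. We may replace the left side by
$\Omega (x - \Phi(x)) \Omega$. Both sides then annihilate $\D$, so by
(F4) they are equal. With $P' = 1 - E - P$ and $R = JPJ$, this says that
$$\Omega \, P'(x \Omega) = R(\Omega x) \, \Omega , \qquad x \in M.$$
By \eqref{dom}, and because $M \Omega$ is a core, we get
$R \Delta^{1/2} \subset \Delta^{1/2} P'$. Taking adjoints,
$P' \Delta^{1/2} \subset \Delta^{1/2} R$. Hence
$$P' \Delta \subset \Delta^{1/2} R \Delta^{1/2} \subset \Delta P' ,$$
so that $P'$ commutes with the spectral projections of $\Delta$. So does
$1 - P'$, the projection onto $H^2$. It follows also that $R$ and $P'$
agree on the range of $\Delta^{1/2}$, which is dense. Thus $P' = JPJ$,
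and this is the projection onto $(H^2_0)^*$.
\end{proof}

\begin{proposition} \label{ann}
We have
$A = \{ x \in M : \Phi(A_0 x) = 0 \} = \{ x \in M : x \Omega \in H^2 \}$.
Moreover $A$ and $A_0$ are invariant under $\sigma_t$.
\end{proposition}

\begin{proof}
If $x \in A$ then $\Phi(A_0 x) = 0$. If $\Phi(A_0 x) = 0$, then
$\langle x \Omega, (\Omega a)^* \rangle = \varphi(ax) = 0$ for
$a \in A_0$, so that $x \Omega \in H^2$ by Proposition \ref{l2}.

Suppose now that $x \Omega \in H^2$. By Proposition \ref{l2},
$\Omega x = \Delta^{1/2}(x \Omega)$ is in $H^2$ too. Since
$H^2 \perp (H^2_0)^*$, we deduce that
\begin{equation} \label{kill}
\tr \big( (\Omega \eta_1 - \eta_2 \Omega) x \big)
= \tr(\eta_1 \, x \Omega) - \tr(\eta_2 \, \Omega x) = 0 ,
\qquad \eta_1, \eta_2 \in H^2_0 .
\end{equation}

We claim that $K x \subset K$ for every invariant subspace $K$ of
$L^2(M)$. Let $Q$ be the projection onto $K$. Given $y \in M$, put
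$k = Q(y \Omega)$ and $\ell = y \Omega - k$, and write
$y^* k = \eta_1 + \delta + \eta_2^*$ with $\eta_1, \eta_2 \in H^2_0$ and
$\delta \in L^2(\D)$. Lemma \ref{key} with $b = 1$ gives
$k^* k \equiv \Omega \eta_2^* + \eta_2 \Omega$. Hence
$$\ell^* k = \Omega y^* k - k^* k \equiv \Omega \eta_1 - \eta_2 \Omega .$$
The left side annihilates $\D$ because $\ell \perp k \D$. So does the
right side, since \eqref{kill} applies to elements of $\D$ in place of
$x$. Therefore $\ell^* k = \Omega \eta_1 - \eta_2 \Omega$, and
\eqref{kill} yields $\langle kx, \ell \rangle = 0$. In other words, the
bounded linear operator $S \zeta = (1 - Q)((Q \zeta) x)$ satisfies
$\langle S \zeta, \zeta \rangle = 0$ for all $\zeta$ in the dense
subspace $M \Omega$. By polarization $S = 0$, which is the claim.

Let $f \in L^1(M)$ annihilate $A$, and write $f = \eta^* \xi$ with
$\xi, \eta \in L^2(M)$. Then $\eta \perp [\xi A]_2$, while
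$\xi x \in [\xi A]_2$ by the claim. So $\tr(fx) = 0$. Since $A$ is weak*
closed, $x \in A$.

Finally, $\Delta^{it} H^2 = H^2$, so $\sigma_t(A) = A$. As $\Phi$
commutes with $\sigma_t$ by Takesaki's theorem
\cite[Section IX.4]{Tak}, also $\sigma_t(A_0) = A_0$.
\end{proof}

\begin{proposition} \label{dense}
The space $A + A^*$ is weak* dense in $M$.
\end{proposition}

\begin{proof}
It is enough to show that a selfadjoint $f \in L^1(M)$ with
$\tr(fA) = 0$ vanishes. Write $f = \xi s \xi$, where $\xi = |f|^{1/2}$
and $s \in M$ is a selfadjoint contraction. Let $Q$ be the projection
onto $K = [\xi A]_2$, and let $T = Qs|_K$, a selfadjoint contraction on
$K$. Since $\langle \xi a, s \xi \rangle = \tr(fa) = 0$ for $a \in A$,
we have $T \xi = 0$. Let $N$ be the projection of $L^2(M)$ onto
$\Ker T$.

Fix $y \in M$. On the connected open set
$G = {\mathbb C} \setminus \{ t \in {\mathbb R} : |t| \geq 1 \}$ define
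$$k(z) = (1 + zT)^{-1} Q(y \Omega), \qquad
\rho(z) = (1 - P)(y^* k(z)),$$
$$F(z) = k(\bar{z})^* (1 + zs) k(z) - \Omega \rho(z)
- \rho(\bar{z})^* \Omega .$$
Then $F : G \to L^1(M)$ is holomorphic. For $-1 < t < 1$, Lemma
\ref{key} with $b = 1 + ts$ shows that $F(t) \in L^1(\D)$. By the
identity theorem, applied in $L^1(M)/L^1(\D)$, we have
$F(z) \in L^1(\D)$ for all $z \in G$.

By the spectral theorem, $k(it) \to n = N(y \Omega)$ in norm as
$t \to \pm \infty$. In particular $\rho(it)$ stays bounded, and
$F(it)/(it) \to n^* s n$. Thus $n^* s n \in L^1(\D)$. Now let
$y \Omega$ tend to $\xi$. Then $n \to N \xi = \xi$, and so
$f = \xi s \xi \in L^1(\D)$. Since $f$ annihilates $\D$, it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{max}]
Here $M$ is arbitrary. We know that (iii) $\Rightarrow$ (ii)
$\Rightarrow$ (i). Assume (i), and let $e \in \Sigma$. Then $eAe$ is a
$\Phi$-subalgebra of $eMe$, with $(eAe)_0 = e A_0 e$. It satisfies (U),
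because an element of $e L^1(M) e$ which annihilates $e A_0 e$
annihilates $A_0$. So the results above apply to $eAe$. For each
$x \in M$ we have $exe \to x$ weak* along $\Sigma$. Hence Proposition
\ref{dense} gives (ii).

If $\Phi(A_0 x) = 0$, then
$\Phi(e A_0 e \cdot exe) = \Phi(e A_0 e x) e = 0$. So $exe \in A$ by
Proposition \ref{ann}, and in the limit $x \in A$. This proves the first
formula for $A$, and the second follows by considering $A^*$. Any
element $x$ of a subdiagonal algebra containing $A$ satisfies
$\Phi(A_0 x) = 0$. Hence $A$ is maximal.
\end{proof}

\section{Factorization, and change of exponent}

From now on $A$ is subdiagonal. Until the last proof of this section we
again assume that there is a faithful normal state
$\varphi = \varphi \circ \Phi$, and keep the notation of Section 2. We
put $h^0 = 1$, and omit the subscript on $[\, \cdot \,]$ when the
exponent is determined by the context.

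Let $B$ be $A$ or $A_0$. Then
\begin{equation} \label{swap}
[B h^s] = [h^s B], \qquad s > 0 .
\end{equation}
This follows from Proposition \ref{ann} by the usual smoothing argument
(cf.\ \cite[Lemma 1.1]{JX}). For $x \in B$, the entire elements
$x_n = (n/\pi)^{1/2} \int e^{-nt^2} \sigma_t(x) \, dt$ converge
boundedly and strong* to $x$, and $\sigma_z(x_n) \in B$ for all
$z \in {\mathbb C}$. Also $x_n h^s = h^s \sigma_{is}(x_n)$ and
$h^s x_n = \sigma_{-is}(x_n) h^s$. Now use (F2). By \eqref{swap}, if $L$
is an invariant subspace then so is $[L h^s]$.

In the tracial theory one changes the exponent by factoring a positive
invertible $b$ as $a^* a$, with $a$ invertible in $A$. This is not
available in our setting. However, the projection argument of Helson and
Lowdenslager \cite{HL} and Arveson \cite{AIOA} still gives a one-sided
statement, which will be enough.

\begin{lemma} \label{fact}
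Let $b \in M$ be positive and invertible. There exist $v \in A$ and
$\delta \in L^2(\D)_+$ such that
$$v^* b v \leq 1, \qquad \Phi(v) \delta = \Omega, \qquad
\Vert \delta \Vert_2^2 \leq \varphi(b).$$
\end{lemma}

\begin{proof}
Let $\eta$ minimize the equivalent Hilbert norm
$\Vert b^{1/2} \eta \Vert_2$ on $\Omega + H^2_0$. Then
$b \eta \perp H^2_0$ and $\eta A_0 \subset H^2_0$, so that
$\eta^* b \eta \in L^1(\D)$ by (U). Thus in the polar decomposition
$b^{1/2} \eta = u \delta$ we have $\delta \in L^2(\D)_+$. By minimality,
$\Vert \delta \Vert_2^2 \leq \Vert b^{1/2} \Omega \Vert_2^2
= \varphi(b)$. Put $v = b^{-1/2} u$, so that $v^* b v = u^* u \leq 1$
and $v \delta = \eta$. Applying $E$ gives $\Phi(v) \delta = \Omega$.
Since $u^* u$ is the support of $\delta$, (F3) applied to $\D$ gives
$$v \Omega = v u^* u \Omega \in v [\delta \D]_2 \subset [\eta \D]_2
\subset H^2 .$$
So $v \in A$ by Proposition \ref{ann}.
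\end{proof}

\begin{lemma} \label{split}
Let $0 < q \leq \infty$ and $1/p = 1/q + 1/2$. For each $x \in M$ there
are $z \in L^q(M)$ and $y \in M$ with
$$x h^{1/q} = z y, \qquad \Vert z \Vert_q = \Vert y \Omega \Vert_2
= \Vert x h^{1/p} \Vert_p^{1/2} .$$
\end{lemma}

\begin{proof}
We may assume that $x \neq 0$. By rescaling, it suffices to factor
$x h^{1/q} = zy$ with
$\Vert z \Vert_q \Vert y \Omega \Vert_2 = \Vert x h^{1/p} \Vert_p$. If
$q = \infty$, take $z = 1$ and $y = x$. Otherwise $p < 2$. Let
$\xi = x h^{1/p}$, with polar decomposition $\xi = u |\xi|$. Since
$|\xi|^2 \leq \Vert x \Vert^2 h^{2/p}$, (F3) shows first that
$|\xi|^p \leq \Vert x \Vert^p h$, and then that
$|\xi|^{p/2} = y \Omega$ for some $y \in M$. Put $z = u |\xi|^{p/q}$.
Then $z y \Omega = \xi = x h^{1/q} \Omega$, so $zy = x h^{1/q}$. Also
$\Vert z \Vert_q \Vert y \Omega \Vert_2
= \Vert \xi \Vert_p^{p/q + p/2} = \Vert \xi \Vert_p$.
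\end{proof}

The next lemma is our substitute for the classical device of damping a
function by an outer function close to $1$.

\begin{lemma} \label{cut}
Let $0 < q \leq \infty$ and $1/p = 1/q + 1/2$. Suppose that
$\xi_n \in L^q(M)$ and $\Vert \xi_n \Omega \Vert_p \to 0$. Then there
are contractions $v_n \in A$ such that $v_n \to 1$ strong* and
$\Vert \xi_n v_n \Vert_q \to 0$.
\end{lemma}

\begin{proof}
Adding a null sequence of $L^q(M)$ to $(\xi_n)$ affects neither the
hypothesis nor the conclusion. So by (F3) we may assume that
$\xi_n \in M h^{1/q}$. By Lemma \ref{split}, $\xi_n = z_n y_n$ with
$\Vert z_n \Vert_q = \Vert y_n \Omega \Vert_2 \to 0$. Apply Lemma
\ref{fact} to $b = 1 + y_n^* y_n$, obtaining $v_n$ and $\delta_n$. Both
$v_n$ and $y_n v_n$ are contractions, so
$\Vert \xi_n v_n \Vert_q \leq \Vert z_n \Vert_q \to 0$.

We have $h = \delta_n \Phi(v_n)^* \Phi(v_n) \delta_n \leq \delta_n^2$.
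The Powers--St{\o}rmer inequality \cite{H} now gives
$$\Vert \delta_n - \Omega \Vert_2^2 \leq \Vert \delta_n^2 - h \Vert_1
= \Vert \delta_n \Vert_2^2 - 1 \leq \Vert y_n \Omega \Vert_2^2 \to 0 .$$
Hence $\varphi(v_n)
= 1 + \langle \Phi(v_n)(\Omega - \delta_n), \Omega \rangle \to 1$. Both
$\Vert (1 - v_n) \Omega \Vert_2^2$ and
$\Vert (1 - v_n^*) \Omega \Vert_2^2$ are at most
$2 - 2 \, {\rm Re} \, \varphi(v_n)$. Since $\Omega$ is separating and
$(v_n)$ is bounded, $v_n \to 1$ strong*.
\end{proof}

\begin{proposition} \label{cancel}
Let $L$ be an invariant subspace of $L^q(M)$, $0 < q \leq \infty$, and
let $s > 0$. If $\xi \in L^q(M)$ and $\xi h^s \in [L h^s]$, then
$\xi \in L$.
\end{proposition}

\begin{proof}
First let $s = 1/2$. Choose $\xi_n \in L$ with
$(\xi_n - \xi) \Omega \to 0$, and let $(v_n)$ be given by Lemma
\ref{cut} for the sequence $(\xi_n - \xi)$. The elements
$\xi_n v_n = (\xi_n - \xi) v_n + \xi v_n$ of $L$ converge to $\xi$, in
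$L^q(M)$ by (F2) if $q < \infty$, and weak* if $q = \infty$. So
$\xi \in L$.

The case $s = m/2$, $m \in {\mathbb N}$, follows by induction. Indeed
the case just proved, applied to the invariant subspace
$[L h^{(m-1)/2}]$, shows that $\xi h^{(m-1)/2}$ belongs to that
subspace. For general $s$, choose $m > 2s$ and multiply on the right by
$h^{m/2 - s}$, to get $\xi h^{m/2} \in [L h^{m/2}]$.
\end{proof}

We can now extend Saito's theorem \cite{Sai} on the density of the
bounded elements of an invariant subspace.

\begin{proposition} \label{saito}
If $K$ is an invariant subspace of $L^p(M)$, $0 < p < \infty$, then
$K \cap M h^{1/p}$ is dense in $K$.
\end{proposition}

\begin{proof}
Suppose first that $p \geq 1$, and let
$L = \{ \eta \in L^{p'}(M) : \tr(\eta K) = 0 \}$. Then $L$ is closed and
$AL \subset L$, so $L^*$ is an invariant subspace for the subdiagonal
algebra $A^*$. The space $X = \{ x \in M : x h^{1/p} \in K \}$ is the
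annihilator of $h^{1/p} L \subset L^1(M)$. Suppose that
$\eta \in L^{p'}(M)$ annihilates $X h^{1/p}$. Then $h^{1/p} \eta$
annihilates $X$, and hence lies in $[h^{1/p} L]_1$. Taking adjoints, and
applying Proposition \ref{cancel} to $A^*$, we find that $\eta \in L$.
By the Hahn--Banach theorem, $X h^{1/p}$ is dense in $K$.

For $p < 1$ write $1/p = 1/q + 1$. By induction we may suppose that the
result is known for $q$. Let $\xi \in K$, and factor
$\xi = \xi_1 \xi_2$ with $\xi_1 \in L^q(M)$ and $\xi_2 \in L^1(M)$. The
invariant subspace $\{ \zeta \in L^1(M) : \xi_1 \zeta \in K \}$ contains
$\xi_2$. So by the case $p = 1$, $\xi$ is a limit of elements of $K$ of
the form $\xi_1 x h$, with $x \in M$. Each such $\xi_1 x$ lies in
$K' = \{ \zeta \in L^q(M) : \zeta h \in K \}$, which is an invariant
subspace by \eqref{swap}. Hence $\xi_1 x$ is a limit of elements
$x' h^{1/q} \in K'$ with $x' \in M$, and then $\xi_1 x h$ is the limit
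of the elements $x' h^{1/p} \in K$.
\end{proof}

{\bf Remark.} The additional assumptions in \cite{BR} are that
$K \cap L^2(M) h^{1/p - 1/2}$ be dense in $K$ if $1 \leq p < 2$, and
that $K$ contain each $\xi \in L^p(M)$ with
$\xi h^{1/2 - 1/p} \in [K h^{1/2 - 1/p}]_2$ if $2 < p < \infty$. By the
last two propositions, they always hold.

\begin{proof}[Proof of Theorem \ref{main} (4)]
Now $M$ is arbitrary, and we apply the above to the corners
$eAe \subset eMe$, $e \in \Sigma$. Let $B$ be $A$ or $A_0$. We first
show that for $Y \subset M$,
\begin{equation} \label{rules}
([Y]_\infty)_{(p)} = Y_{(p)}, \qquad [Y_{(p)} B]_p = (YB)_{(p)}, \qquad
H^p = A_{(p)} .
\end{equation}
These formulae, and (4), are trivial if $p = \infty$, so let
$p < \infty$. The first formula follows from (F2). The others follow
from the equality $[B L^p(\D)]_p = [L^p(\D) B]_p$. To see this, let
$a \in B$ and $\delta \in L^p(\D)$, and choose $e \in \Sigma$ such that
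$\delta$ and $a \delta$ lie in $L^p(eMe)$. By (F3) and \eqref{swap},
$$a \delta = (eae) \delta \in [eBe \, h_e^{1/p}]_p
= [h_e^{1/p} \, eBe]_p \subset [L^p(\D) B]_p .$$
The reverse inclusion is symmetric.

By \eqref{rules} and (F2), the maps $X \mapsto X_{(p)}$ and
$K \mapsto K^\flat$ take invariant subspaces to invariant subspaces.
They preserve inclusion, and clearly $(K^\flat)_{(p)} \subset K$ and
$X \subset (X_{(p)})^\flat$. It remains to reverse these two inclusions.

Let $\xi \in K$, and choose $e \in \Sigma$ with $\xi \in L^p(eMe)$. By
Proposition \ref{saito} applied to $K \cap L^p(eMe)$, $\xi$ is a limit
of elements $x h_e^{1/p} \in K$ with $x \in eMe$. For such $x$ we have
$x L^p(\D) = x [h_e^{1/p} \D]_p \subset K$, so $x \in K^\flat$. Thus
$\xi \in (K^\flat)_{(p)}$.

Let $x \in (X_{(p)})^\flat$ and $f \in \Sigma$. Then $x h_f^{1/p}$ lies
in the closed span of a sequence of products $x_n \delta_n$, with
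$x_n \in X$ and $\delta_n \in L^p(\D)$. Choose $f' \geq f$ in $\Sigma$
with all $\delta_n \in L^p(f' \D f')$, and replace $x_n$ by $x_n f'$.
Applying (F5) to $x h_f^{1/2}$ and the elements $x_n h_{f'}^{1/2}$, we
find $e \geq f'$ in $\Sigma$ such that $xf$ and all the $x_n$ lie in
$eMe$. Put $X_e = X \cap eMe$. The space
$[X_e h_e^{1/p}]_p = [X_e L^p(e \D e)]_p$ is a right $e \D e$-module
which contains $x h_f^{1/p}$. So it contains
$x [h_f^{1/p} e \D e]_p = x f L^p(e \D e)$, and in particular it
contains $x f h_e^{1/p}$. By Proposition \ref{cancel}, $xf \in X_e$.
Letting $f$ increase to $1$, we get $x \in X$.
\end{proof}

\section{The case of $L^p$ for $0 < p \leq \infty$}

In view of (4), the decomposition need only be carried out once, and it
is convenient to do this in $M$ itself. The argument adapts the
wandering subspace method of \cite{N,BL,L}.

\begin{proposition} \label{inf}
Let $X$ be an invariant subspace of $M$, and let
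$V = \{ w \in X : w^* X \subset A \}$. Then $V^* V \subset \D$, and
there are partial isometries $u_i \in V$ with mutually orthogonal ranges
such that, for $r = \sum_i u_i u_i^*$:
\begin{itemize}
\item[(a)] $V = [\sum_i u_i \D]_\infty$,
\item[(b)] $rX$ and $Z = (1-r) X$ are invariant subspaces contained in
$X$, and $rX = [\sum_i u_i A]_\infty = [VA]_\infty$,
\item[(c)] $Z = [Z A_0]_\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
Clearly $V$ is a weak* closed right $\D$-module, and
$V^* V \subset A \cap A^* = \D$. If $w \in V$ has polar decomposition
$u|w|$, then $|w| \in \D$, and so
$u = \lim_{\epsilon \to 0} w (|w| + \epsilon)^{-1}$ lies in $V$. Let
$(u_i)$ be a maximal family of nonzero partial isometries in $V$ with
mutually orthogonal ranges.

(a) \ For $w \in V$ we have
$rw = \sum_i u_i (u_i^* w) \in [\sum_i u_i \D]_\infty \subset V$. So
$(1-r) w \in V$. By polar decomposition and the maximality of the
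family, $(1-r) w = 0$.

(b) \ For $x \in X$ we have
$rx = \sum_i u_i (u_i^* x) \in [\sum_i u_i A]_\infty \subset X$. Hence
$rX = \{ x \in X : rx = x \}$ and $Z = \{ x \in X : rx = 0 \}$. Together
with (a), this gives (b).

(c) \ By Theorem \ref{main} (4) and \eqref{rules}, it suffices to show
that the right $\D$-module $Y = Z_{(2)} \ominus [Z_{(2)} A_0]_2$ is
zero. Let $\xi \in Y$, with polar decomposition $u |\xi|$. Since
$\xi \perp \xi A_0$, (U) gives $|\xi| \in L^2(\D)$. By (F3),
$u L^2(\D) = u [\, |\xi| \D]_2 \subset Y$. In particular
$u \in (Z_{(2)})^\flat = Z$.

Let $z \in Z$, $a \in A_0$, and $\delta, \delta' \in L^2(\D)$. By
\eqref{rules}, $z a \delta \in [Z_{(2)} A_0]_2$, and so
$$\tr(\delta \delta'^* \, u^* z a)
= \langle z a \delta, u \delta' \rangle = 0 .$$
Thus $\Phi(u^* z A_0) = 0$, and $u^* z \in A$ by Theorem \ref{max}.
Since $ru = 0$, we have $u^* X = u^* Z \subset A$. So $u \in V$, and (a)
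gives $u = ru = 0$.
\end{proof}

The next result gives the contractivity in (3). For $X = A$ it says that
$\Phi$ is contractive on $H^p$. For $p < 1$ in the tracial case this is
due to Bekjan and Xu \cite{BX}, who also descend in $p$ by
factorization.

\begin{proposition} \label{contr}
Let $X$ and $V$ be as above, let $X_0 = [X A_0]_\infty$, and let
$0 < p \leq \infty$. Then $\Vert w \Vert_p \leq \Vert w + k \Vert_p$ for
all $w \in V_{(p)}$ and $k \in (X_0)_{(p)}$.
\end{proposition}

\begin{proof}
Let $w' \in V$, $x' \in X_0$, and $x = w' + x'$. Since
$w'^* x' \in A_0$, we have
\begin{equation} \label{schw}
\Phi(x^* x) = w'^* w' + \Phi(x'^* x') \geq w'^* w' .
\end{equation}
This settles the case $p = \infty$.

Let $p < \infty$. Finitely many elements of $L^p(\D)$ always lie in
$L^p(e \D e) = [e \D e \, h_e^{1/p}]_p$ for a single $e \in \Sigma$. So
by continuity we may assume that $w = w' h^{1/p}$ and $k = x' h^{1/p}$,
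where $h = h_e$, $w' \in Ve$ and $x' \in X_0 e$. Again put
$x = w' + x'$. If $p \geq 2$, then by \eqref{schw} and (F4),
$$\Vert w \Vert_p^2
\leq \Vert h^{1/p} \Phi(x^* x) h^{1/p} \Vert_{p/2}
\leq \Vert h^{1/p} x^* x h^{1/p} \Vert_{p/2}
= \Vert w + k \Vert_p^2 .$$

If $p < 2$, write $1/p = 1/q + 1/2$. By induction we may suppose that
the proposition holds for $q$. Let $c = \Vert x h^{1/p} \Vert_p$. Lemma
\ref{split}, applied to $|x| \in eMe$, gives $|x| h^{1/q} = zy$ with
$\Vert z \Vert_q = \Vert y h^{1/2} \Vert_2 = c^{1/2}$. Given
$\epsilon > 0$, apply Lemma \ref{fact} in $eMe$ to
$b = y^* y + \epsilon e$. We obtain $v \in eAe$ and
$\delta \in L^2(e \D e)$ with
$$\Vert y v \Vert \leq 1, \qquad \Phi(v) \delta = h^{1/2}, \qquad
\Vert \delta \Vert_2^2 \leq c + \epsilon .$$
Put $w_1 = w' h^{1/q} \Phi(v) \in V_{(q)}$. By \eqref{rules},
$$x h^{1/q} v - w_1 = x' h^{1/q} v + w' h^{1/q} (v - \Phi(v))
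\in (X_0)_{(q)} .$$
Therefore $\Vert w_1 \Vert_q \leq \Vert x h^{1/q} v \Vert_q
= \Vert z y v \Vert_q \leq c^{1/2}$. Since $w = w_1 \delta$, H\"older's
inequality gives $\Vert w \Vert_p \leq c^{1/2} (c + \epsilon)^{1/2}$.
Now let $\epsilon \to 0$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
Let $X = K^\flat$, and let $V, u_i, r, Z$ and $X_0$ be as above. By (4)
and \eqref{rules} we have $K = X_{(p)}$,
$[WA]_p = ([VA]_\infty)_{(p)}$, and $[K A_0]_p = (X_0)_{(p)}$. So by
(4), an invariant subspace $K$ is of type 1 (resp.\ type 2) exactly when
$K^\flat$ is.

(1) \ Put $K_1 = (rX)_{(p)}$ and $K_2 = Z_{(p)}$. Then $K_1 = rK$ and
$K_2 = (1-r) K$, so $K = K_1 \oplus^{col} K_2$. By Proposition \ref{inf}
(c), $K_2$ is of type 2. The wandering subspace of $rX$ contains $V$, so
$K_1$ is of type 1 by Proposition \ref{inf} (b).

Suppose that $K = K_1' \oplus^{col} K_2'$ is another such decomposition,
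and let $X_j = (K_j')^\flat$. By (4), $X = [X_1 + X_2]_\infty$. Also
$L^p(\D) X_1^* X_2 L^p(\D) = (0)$, whence $X_1^* X_2 = (0)$. So if $r'$
is the join of the range projections of the elements of $X_1$, then
$r' X = X_1$ and $(1 - r') X = X_2$. For $w \in X_1$ we have
$w^* X = w^* X_1$, so the wandering subspace of $X_1$ is contained in
$V$. As $X_1$ is of type 1, $X_1 \subset [VA]_\infty = rX$. On the other
hand, if $w \in V$ then
$$w^* (1 - r') w \in w^* X_2 = w^* [X_2 A_0]_\infty \subset A_0 .$$
Since $\Phi$ is faithful, $(1 - r') w = 0$. Thus $V \subset X_1$, and
$X_1 = rX$. It follows that $r' = r$ and $X_2 = Z$. By (4),
$K_j' = K_j$.

(2) \ By Proposition \ref{inf} (b) and \eqref{rules},
$[WA]_p = (\sum_i u_i A)_{(p)} = \oplus^{col}_i \, u_i H^p$. This gives
one direction. Conversely, suppose that $K = \oplus^{col}_j \, u_j' H^p$
for some family $(u_j')$ as in (2). By (4),
$X = [\sum_j u_j' A]_\infty$. Hence $(u_j')^* X \subset A$, so that
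$u_j' \in V$ and $X = [VA]_\infty$.

(3) \ Since $V^* V \subset \D$, we have $W^* W \subset L^{p/2}(\D)$.
Indeed $W = \oplus^{col}_i \, u_i L^p(\D)$ by Proposition \ref{inf} (a).
Parts (b) and (c) of that result show that $X = [V + X_0]_\infty$, so
$W + [K A_0]_p$ is dense in $K$. By Proposition \ref{contr} this sum is
direct and the projection onto $W$ is contractive. The sum is therefore
closed, by completeness if $p < \infty$, and by weak* compactness of
balls and the Krein--Smulian theorem if $p = \infty$. So it equals $K$.

For the converse, let $A$ be any $\Phi$-subalgebra. By Theorem \ref{max}
we need only verify (U). Let $g \in L^1(M)_+$ with $\tr(g A_0) = 0$, and
put $\xi = g^{1/2}$ and $K = [\xi A]_2$. Then
$\xi \in W = K \ominus [K A_0]_2$, and so $K = [WA]_2$. If
$W^* W \subset L^1(\D)$, then $g = \xi^* \xi \in L^1(\D)$. If instead
(2) holds, write $K = \oplus^{col}_i \, u_i H^2$. We have
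$u_i^* \xi \in H^2$, and $u_i^* \xi \perp H^2_0$ since
$u_i H^2_0 \subset [K A_0]_2$. Thus $u_i^* \xi \in L^2(\D)$, and
$g = \sum_i |u_i^* \xi|^2 \in L^1(\D)$.
\end{proof}

As in \cite{BL}, an inner-outer factorization follows.

\begin{corollary}
Let $A$ be subdiagonal, let $0 < p < \infty$, and let $f \in L^p(M)$ be
such that $[fA]_p$ is of type 1. Then $f = \sum_i u_i g_i$ in $L^p(M)$,
where the $u_i$ are as in Theorem {\rm \ref{main} (2)}, and
$g_i \in H^p$ satisfies $[g_i A]_p = u_i^* u_i H^p$. If $f \in H^p$,
then each $u_i$ lies in $A$.
\end{corollary}

\begin{proof}
Write $K = [fA]_p = \oplus^{col}_i \, u_i H^p$, and put
$g_i = u_i^* f$. Then $[g_i A]_p = [u_i^* K]_p = u_i^* u_i H^p$, and
$f = \sum_i u_i u_i^* f$ by (F2). If $f \in H^p$, then
$u_i \in K^\flat \subset (H^p)^\flat = A$, by \eqref{rules} and Theorem
\ref{main} (4).
\end{proof}

{\bf Closing remark.} By Theorem \ref{max} and Proposition \ref{ann},
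the hypotheses of maximality and of modular invariance may be deleted
from results about weak* closed subdiagonal subalgebras of
$\sigma$-finite von Neumann algebras. Our arguments do depend on the
faithful normal expectation, so they do not cover the approximately
subdiagonal algebras of \cite{LX}. Also, like its predecessors, Theorem
\ref{main} does not classify the type 2 subspaces. It does show that
this is the same problem for every $p$.

\end{document}
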